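\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Search}{\mathsf{Search}}
\newcommand{\LDT}{\mathsf{LDT}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Random $k$-CNFs are Hard for Tree-like Cutting Planes\\ up to the Optimal Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exponent of the number of clauses at which random $k$-SAT becomes easy for tree-like Cutting Planes. For every fixed $k\ge3$ and $\gamma>0$, a random $k$-CNF with at most $n^{k-1-\gamma}$ clauses requires tree-like refutations of length $\exp(n^{\Omega(1)})$, even with arbitrary coefficients and semantic inferences. The exponent $k-1$ is optimal, and it lies beyond the exponent $k/2$ at which spectral algorithms succeed. In the same range we obtain exponential length lower bounds for dag-like Cutting Planes in small polynomial space, and polynomial depth lower bounds for Stabbing Planes. All of these follow from a criterion that applies to arbitrary formulas: if every small set of clauses contains $1+\eps$ times as many variables as clauses, then no shallow tree of linear inequalities can find a falsified clause.
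\end{abstract}

\section{Introduction}

Let $\F(m,n,k)$ be the distribution of formulas obtained by drawing $m$ clauses of width $k$ on $n$ variables, uniformly and independently. Such a formula is unsatisfiable with high probability once $m\ge 2^kn$. Certifying this is another matter, and Feige showed that the apparent difficulty of doing so implies hardness of approximation for many problems \cite{feige}. The formulas become easier to refute as $m$ grows, so one can measure a method of reasoning by the number of clauses it needs.

There are two landmarks on this scale. Backtracking search (DPLL, or tree-like Resolution) runs in polynomial time at about $n^{k-1}$ clauses and needs exponential time polynomially below that \cite{bkps,bw}. Spectral algorithms, and with them constant-degree Sum-of-Squares, succeed already at $n^{k/2}\,\mathrm{polylog}\,n$ clauses \cite{fo,aow}. For $k=3$ the two landmarks are $n^2$ and $n^{3/2}$.

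It is natural to ask where integer programming falls. Its basic proof system is \emph{Cutting Planes}, whose lines are linear inequalities. Fleming, Pankratov, Pitassi and Robere \cite{fppr} and Hrube\v{s} and Pudl\'ak \cite{hp} proved exponential Cutting Planes lower bounds for random formulas of width $\Theta(\log n)$. The authors of \cite{fppr} also asked for an understanding of Cutting Planes on arbitrary formulas, comparable to what we have for Resolution. Their method divides the variables between two players, and it cannot be applied in that form to dense formulas of constant width. Once $m/n$ exceeds a constant depending on $k$, with high probability every set of $n/2$ variables spans an unsatisfiable subformula, and then one of the players can find a falsified clause alone.

We answer the question for tree-like proofs, for every width $k\ge 3$ and throughout the range of densities. If $m\le n^{k-1-\gamma}$, where $0<\gamma\le k-2$, then with high probability every tree-like Cutting Planes refutation has length at least
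\[
\exp_2\!\big(n^{\gamma/(7(k-2))}\big).
\]
At $m=n^{k-1-\gamma}$ with $\gamma<k-2$, DPLL has refutations of length $\exp(O(n^{\gamma/(k-2)}))$ \cite{bkps}. So the iterated logarithm of the optimal length is determined up to a factor of $7$, and tree-like Cutting Planes has the same threshold exponent $k-1$ as backtracking. Between the two landmarks it is exponentially weaker than spectral methods. The same proof gives length--space trade-offs for dag-like Cutting Planes and depth lower bounds for Stabbing Planes, which models branch-and-bound with general disjunctions. We do \emph{not} obtain a lower bound for dag-like refutations in unrestricted space.

The main theorem uses no randomness. Suppose that every set of $t\le r$ clauses of an unsatisfiable formula contains at least $(1+\eps)t$ variables. We show that a decision tree which queries arbitrary linear inequalities needs depth $\tilde\Omega(r^{1/5})$ to find a falsified clause. The hypothesis is only slightly stronger than Hall's matching condition, and it ignores the signs of the literals. In particular it does not require unique neighbours, which the small subformulas of a random 3-CNF need not have beyond $n^{3/2}$ clauses.

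The proof is an adversary argument in two parts. In the first part the adversary satisfies clauses without fixing any values. He \emph{ties} two literals of a clause, committing to give them opposite values. This groups the variables into small blocks, each of which can still be flipped as a whole. We show that he can make any requested block irrelevant to the formula by adding ties elsewhere. In the second part he uses these irrelevant blocks to build an \emph{absorber}: a supply of switches that can cancel the effect of all later ties on the inequalities queried so far.

\subsection{Related Work}

Tree-like Cutting Planes lower bounds begin with Impagliazzo, Pitassi and Urquhart \cite{ipu}, who reduced them to communication complexity. For random formulas of logarithmic width, Sokolov \cite{sokolov} gave another proof of the dag-like lower bound, and Riazanov, Sofronova, Sokolov and Yuan \cite{rssy} proved linear randomized communication lower bounds. De Rezende, Engstr\"om, Ghannane and Risse \cite{regr} proved superpolynomial tree-like bounds for clique formulas on random graphs. For random formulas of constant width, lower bounds are known on the \emph{rank} of Cutting Planes and Lov\'asz--Schrijver proofs \cite{bghmp,aat}. We know of no published superpolynomial bound on the length of tree-like Cutting Planes refutations for these formulas.

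Stabbing Planes was introduced in \cite{sp}, and lower bounds for it on structured formulas appear in \cite{sp,dggm,gp}. Fleming et al.\ \cite{bc} proved depth lower bounds for semantic Cutting Planes on expanding parity constraints. Parity constraints can have shallow Stabbing Planes refutations \cite{sp}, so our argument has to use the fact that a clause excludes only one assignment.

We borrow several ideas. Repairing an expander by a closure operation goes back to Alekhnovich and Razborov \cite{ar}, and our potential function has the form of Hrushovski's predimension \cite{hrushovski}. Lov\'asz \cite{lovasz} showed that under Hall's condition with surplus one can choose a pair from each edge of a hypergraph so that the pairs form a forest. To keep the trees small we use a theorem on confluent flows \cite{confluent}. Flippable partial assignments appear in space lower bounds for random 3-CNFs \cite{space}. Building a gadget in advance to remove a later error is the absorption method of extremal combinatorics \cite{rrs}.

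\section{Definitions and Preliminaries}

Logarithms are to base $2$ unless written $\ln$. Variables take values in $\{-1,1\}$, with $1$ meaning true. A literal is $x_i$ or $-x_i$, and the clause $\ell_1\vee\dots\vee\ell_w$ is identified with the inequality $\ell_1+\dots+\ell_w\ge 2-w$. The substitution $z=(1+x)/2$ recovers the usual $0/1$ encoding. A $k$-CNF has at most $k$ literals per clause.

\begin{defn}
A \emph{semantic Cutting Planes refutation} of a CNF $F$ is a sequence of linear inequalities with real coefficients, ending in $0\ge1$. Each line is a clause of $F$ or follows, over $\{-1,1\}^n$, from at most two earlier lines, called its premises. The \emph{length} is the number of lines. The refutation is \emph{tree-like} if each line is a premise at most once. The \emph{memory} at time $t$ consists of line $t$ and the earlier lines that are premises of lines after $t$. The \emph{space} is the largest size of the memory.
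\end{defn}

The usual rules of Cutting Planes, addition and division with rounding, are special cases.

\begin{defn}
A \emph{Stabbing Planes refutation} of $F$ is a binary tree. Each internal node branches on $\ip az\le\beta$ versus $\ip az\ge\beta+1$, with $a$ and $\beta$ integral. At each leaf, the inequalities on the path, the clauses of $F$ and the bounds $0\le z_i\le1$ have no common real solution.
\end{defn}

\begin{defn}
Let $r$ be a positive integer and $0<\eps\le1$. A CNF is \emph{$(r,\eps)$-expanding} if every set of $t\le r$ of its clauses contains at least $(1+\eps)t$ variables.
\end{defn}

By Hall's theorem any $r$ clauses of such a formula are satisfiable together. An unsatisfiable one therefore has more than $r$ clauses, and so $r\le n$.

\subsection{Search Problems and Linear Decision Trees}

\begin{defn}
For an unsatisfiable CNF $F$, the problem $\Search(F)$ is to find a clause falsified by a given $x\in\{-1,1\}^n$. A \emph{linear decision tree} is a binary tree whose internal nodes ask whether $\ip ax\ge\beta$, for arbitrary $a\in\mathbb R^n$ and $\beta\in\mathbb R$, and whose leaves are labelled by clauses. We write $\LDT(F)$ for the least depth of such a tree that solves $\Search(F)$.
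\end{defn}

The following simulations are standard \cite{ipu,hn,sp}.

\begin{prop}\label{prop:sim}
Let $F$ be an unsatisfiable CNF with $m$ clauses.
\begin{enumerate}
\item If $F$ has a tree-like semantic Cutting Planes refutation of length $\ell$, then $\LDT(F)=O(\log\ell)$.
\item If $F$ has a semantic Cutting Planes refutation of length $\ell$ and space $s$, then $\LDT(F)\le s\lceil\log\ell\rceil$.
\item If $F$ has a Stabbing Planes refutation of depth $h$, then $\LDT(F)\le h+\lceil\log m\rceil$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), query a line whose subtree holds roughly one third to two thirds of the proof. If the line is false, continue inside the subtree, and otherwise discard the subtree. For (2), use binary search to find a time $t$ at which the memory contains a false line although the memory at time $t-1$ does not. Line $t$ is then a falsified clause. For (3), follow $x$ to a leaf. By Farkas' lemma, some nonnegative combination of the clauses is violated by every assignment reaching that leaf. Halve its set of clauses repeatedly, always keeping a half whose combination is violated.
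\end{proof}

We use two facts from combinatorics. The first is the rounding argument of \cite{bf,bg}.

\begin{fact}\label{fact:balance}
If $v_1,\dots,v_p\in\mathbb R^h$ satisfy $\|v_i\|_\infty\le B$, then there are signs $u_i\in\{-1,1\}$ with $\|\sum_i u_iv_i\|_\infty\le hB$.
\end{fact}
\begin{proof}
A vertex of the polytope $\{\lambda\in[-1,1]^p:\sum_i\lambda_iv_i=0\}$ has at most $h$ coordinates in $(-1,1)$. Round each of them to a nearest sign.
\end{proof}

\begin{fact}[Confluent flows \cite{confluent}]\label{fact:confluent}
Consider a directed graph with $s\ge1$ sinks and a nonnegative demand at each vertex. Suppose that the demands can be routed to the sinks by a flow in which, at every vertex, the demand plus the incoming flow is at most $\kappa$. Then there are vertex-disjoint trees, each directed towards a sink, which contain all vertices of positive demand and each have total demand at most $\kappa(1+\ln s)$.
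\end{fact}

\section{Relating Expansion and Linear Decision Trees}

In this section we prove the main theorem.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. If $F$ is an unsatisfiable $(r,\eps)$-expanding $k$-CNF on $n$ variables and $k\le\eps^2r/30$, then
\[
\LDT(F)\ \ge\ c\left(\frac{\eps^6\,r}{\log^4n}\right)^{1/5}.
\]
\end{thm}

The surplus $\eps$ cannot be dropped. In the formula $x_1,\ \neg x_1\vee x_2,\ \dots,\ \neg x_{n-1}\vee x_n,\ \neg x_n$, any $t\le n$ clauses contain at least $t$ variables, yet binary search finds a falsified clause.

\subsection{The Freezing Game}

A \emph{block} is a nonzero vector $b\in\{-1,0,1\}^n$. Its \emph{size} $|b|$ is the size of its support, and we say that $b$ contains the variables in its support. A \emph{combination} of vectors is a linear combination with coefficients in $\{-1,0,1\}$.

A \emph{position} is a set $\B$ of blocks whose supports partition the variables, with each block labelled \emph{live} or \emph{frozen}. It determines the set of assignments
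\[
Q(\B)=\Big\{\sum_{b\in\B}u_b\,b\ :\ u_b\in\{-1,1\}\Big\}.
\]
In the \emph{freezing game}, a responder first picks a position in which all blocks are live. A \emph{request} names a live block $b$, and the responder replies with a new position. In the new position, $b$ and all previously frozen blocks must be frozen blocks, unchanged. Every other block must be a combination of previously live blocks. Thus the responder may merge live blocks other than $b$ and may freeze some of the results, and $Q(\B)$ can only shrink.

\begin{lem}[Freezing Lemma]\label{lem:freeze}
Let $F$ be $(r,\eps)$-expanding and suppose that $R=\lfloor\eps^2r/15\rfloor\ge1$. The responder has a strategy for $R$ requests under which every position $\B$ has the following properties.
\begin{enumerate}
\item[(i)] Live blocks have size at most $3/\eps$, and frozen blocks have size at most $18(1+\ln n)/\eps^2$.
\item[(ii)] Every clause that meets at most one live block is satisfied by all of $Q(\B)$.
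\end{enumerate}
\end{lem}

The blocks will be merged along the forests given by the next lemma.

\begin{lem}\label{lem:forest}
Let $\eta>0$. Consider a hypergraph on at most $n$ vertices, possibly with repeated edges, in which any $t$ edges cover at least $(1+\eta)t$ vertices. Then one can choose a pair of distinct vertices from each edge so that the pairs are the edges of a forest (in particular, no pair is chosen twice), and each tree has at most $(1+\eta)(1+\ln n)/\eta$ edges.
\end{lem}
\begin{proof}
We may assume that there is at least one edge. By Hall's theorem the edges $X$ have distinct representatives $v_X\in X$. By the max-flow min-cut theorem there are also weights $f(X,v)\ge0$, for $v\in X$, with
\[
\sum_{v}f(X,v)=1+\eta\qquad\text{and}\qquad\sum_Xf(X,v)\le1 .
\]
For each edge $X$ and each $v\in X\setminus\{v_X\}$, send flow $f(X,v)$ along an arc from $v_X$ to $v$. The vertex $v_X$ emits $1+\eta-f(X,v_X)$ and receives at most $1-f(X,v_X)$. Let its demand be the difference, which is at least $\eta$. The vertices that represent no edge are the sinks, with demand $0$, and there is at least one of them.

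Demand plus incoming flow is at most $1+\eta$ at every vertex, so Fact~\ref{fact:confluent} applies. In the resulting trees each $v_X$ has one outgoing arc. Its two ends lie in $X$, and we choose this pair. A tree with $t$ edges has demand at least $\eta t$ and at most $(1+\eta)(1+\ln n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:freeze}]
Put $\alpha=1+\eps/2$. For a set $W$ of variables, let $\cl(W)$ be the number of clauses with all their variables in $W$, and let
\[
\delta(W)=|W|-\alpha\cdot\cl(W).
\]
If $|W|\le r$, expansion gives $\cl(W)<r$ and then $\cl(W)\le|W|/(1+\eps)$. Hence
\begin{equation}\label{eq:delta}
\delta(W)\ge\eps|W|/4\qquad\text{whenever }|W|\le r .
\end{equation}

The responder marks some clauses as \emph{tied}. A tied clause has two literals that lie in one block and take opposite values throughout $Q(\B)$, so it is satisfied by all of $Q(\B)$. Unmarked clauses are \emph{pending}. Suppose that for some pending clauses we have chosen pairs of live blocks met by them, and that these pairs form a forest. We can then merge each tree into a single block, choosing the signs one edge at a time so that all these clauses become tied. We call this \emph{merging along the forest}.

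Let $P$ be the set of variables in frozen blocks. For a set $S$ of live blocks, write $P+S$ for $P$ together with the variables of $S$. Call $S$ \emph{small} if $|P+S|\le r$, and let $p(S)$ be the number of pending clauses with all their variables in $P+S$. The responder maintains four invariants.
\begin{enumerate}
\item[(a)] $|P|\le r$ and $p(\emptyset)=0$.
\item[(b)] Each live block $b$ has $|b|\le3/\eps$, and there are at least $|b|-1$ tied clauses that meet $b$ and have all their variables in $P+\{b\}$.
\item[(c)] $\delta(P+S)\ge\delta(P)$ for every small $S$.
\item[(d)] $p(S)\le|S|-2$ for every small $S$ with $p(S)\ge1$.
\end{enumerate}
Let $S$ be small, with $V$ variables in total. By (a) and (b), $\cl(P+S)-\cl(P)\ge V-|S|+p(S)$. So (c) gives $V\ge\alpha(V-|S|+p(S))$, that is,
\begin{equation}\label{eq:surplus}
|S|\ \ge\ \alpha\,p(S)+\tfrac\eps2\,(V-|S|).
\end{equation}
This did not use (d) or the size bound in (b).

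\medskip\noindent\textbf{Restoring (d).}
Suppose that (a)--(c) hold and that a small set $S$ violates (d). By \eqref{eq:surplus}, any $t$ of the pending clauses inside $P+S$ meet at least $\alpha t$ blocks of $S$, and in particular $|S|\ge2$. Lemma~\ref{lem:forest} gives a forest on $S$ with $p(S)\ge|S|-1$ edges, which must be a spanning tree. Merge along it to obtain a single live block $b$. The number of tied clauses counted in (b) for this block is at least $(V-|S|)+(|S|-1)=|b|-1$. Invariants (a) and (c) persist. Applying \eqref{eq:surplus} to the small set $\{b\}$ gives $|b|\le1+2/\eps\le3/\eps$. The number of live blocks has decreased, so after finitely many such steps (d) holds.

For the initial position, start with the unit vectors as live blocks and with all clauses pending. Then (a) and (b) hold, and (c) holds by \eqref{eq:delta}. Now restore (d).

\medskip\noindent\textbf{Answering a request.}
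Let $b$ be requested. We check below that $\{b\}$ is small. Among the small sets containing $b$, choose $S^*$ to minimize $\delta(P+S^*)$. Take any $t\ge1$ pending clauses inside $P+S^*$, and let $S$ be the set of live blocks other than $b$ that they meet. Applying (d) and \eqref{eq:surplus} to $S\cup\{b\}$ gives
\[
|S|\ge t+1\qquad\text{and}\qquad|S|\ge(1+\eps/2)t-1 .
\]
Averaging, $|S|\ge(1+\eps/4)t$. So Lemma~\ref{lem:forest} gives a forest on $S^*\setminus\{b\}$ with one edge for each pending clause inside $P+S^*$, and with at most $5(1+\ln n)/\eps$ edges per tree. Merge along this forest, and freeze $b$ and all the resulting blocks, including those that form one-vertex trees. Each has size at most
\[
\frac3\eps\Big(1+\frac{5(1+\ln n)}\eps\Big)\le\frac{18(1+\ln n)}{\eps^2}.
\]
The new set of frozen variables is $P+S^*$. Invariants (a) and (b) hold, and (c) follows from the minimality of $S^*$. Finally, restore (d).

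\medskip\noindent\textbf{The number of requests.}
We have $\delta(P+S^*)\le\delta(P+\{b\})\le\delta(P)+3/\eps$. So after $j\le R$ requests $\delta(P)\le3j/\eps$, and \eqref{eq:delta} gives $|P|\le12j/\eps^2\le4r/5$. Since $R\ge1$ we also have $3/\eps\le r/5$. Hence every single live block is small at all times. This justifies the step above. Together with (a) and (d) it also shows that a clause meeting at most one live block is tied, which proves (ii).
\end{proof}

\subsection{The Adversary}

We now prove Theorem~\ref{thm:main}. Suppose that a linear decision tree of depth $D\ge1$ solves $\Search(F)$. We walk down the tree while playing the freezing game against the responder of Lemma~\ref{lem:freeze}. At the end we produce an assignment that reaches a leaf and satisfies its clause.

\medskip\noindent\textbf{Parameters.} Set
\begin{gather*}
L=\lceil3D\log n\rceil,\qquad C=\lfloor3/\eps\rfloor,\qquad\sigma=C(L+1),\qquad B=\lceil18L/\eps^2\rceil,\\
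E=2LB,\qquad K=2E+4\sigma+1,\qquad N=LKC^2,\\
\Theta_0=1+2\sigma(1+LC),\qquad\Theta=2n+2LKC+2\Theta_0 .
\end{gather*}
Live blocks have size at most $C$. Since $L\ge1+\ln n$, all blocks have size at most $B$. We will make at most
\[
D(1+LN)+k=O(D^5\eps^{-4}\log^4n)+k
\]
requests. Assume for contradiction that $D$ is below the bound in the theorem. For small enough $c$ the number of requests is then at most $R$, and $R\le n/15$. The quantities $2\sigma+1$, $D+1$, $LKC$ and $\Theta_0$ are all at most $D(1+LN)\le R$. Hence $\Theta\le3n$ and
\begin{equation}\label{eq:cube}
(2\sigma+1)(D+1)\Theta\le n^3 .
\end{equation}

\medskip\noindent\textbf{The state.}
After $j$ queries with coefficient vectors $a_1,\dots,a_j$, we will have chosen \emph{tolerances} $\tau_1,\dots,\tau_j\ge0$. A vector $y$ is \emph{$t$-neutral} if $|\ip{a_i}y|\le t\tau_i$ for all $i\le j$. The sum of a $t$-neutral and a $t'$-neutral vector is $(t+t')$-neutral. We hold a position $\B$ and an assignment $x\in Q(\B)$ with three properties.

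\begin{description}
\item[Few colours.] The combinations of live blocks that have support size at most $\sigma$ can be coloured with $n^{3j}$ colours so that any two of the same colour differ by a $1$-neutral vector.

\item[Absorber.] There is a set $G$ of at most $L$ live blocks, and each live block $b$ has a vector $\psi(b)\in\{-1,0,1\}^G$ such that $b-\sum_g\psi_g(b)\,g$ is $1$-neutral. For each $g\in G$ there are $K$ \emph{switches of type $g$}. Such a switch $s$ is a combination of frozen blocks, possibly zero, with $s-g$ being $C$-neutral. All switches have pairwise disjoint supports. We let $\psi(s)$ be the unit vector of $\mathbb Z^G$ indexed by $g$.

\item[Balance.] Call the live blocks and the switches \emph{units}. There are signs $u_\pi\in\{-1,1\}$ with $x=w+\sum_\pi u_\pi\pi$, where $\pi$ ranges over the units and $w$ is supported on the remaining variables, and
\[
\Big\|\sum_\pi u_\pi\psi(\pi)\Big\|_\infty\le E .
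\]
\end{description}
For $j=0$ every vector is neutral. So these properties hold with $G=\emptyset$, the initial position, and any $x\in Q(\B)$.

The absorber is used through the following observation. There are at most $n$ live blocks and $LK$ switches. Summing the neutral vectors $\pi-\sum_g\psi_g(\pi)g$ with coefficients $c_\pi$, we find that
\begin{equation}\label{eq:absorb}
|c_\pi|\le2\ \text{ and }\ \sum_\pi c_\pi\psi(\pi)=0
\quad\Longrightarrow\quad
\sum_\pi c_\pi\pi\ \text{ is }(2n+2LKC)\text{-neutral.}
\end{equation}

Suppose that the next query asks whether $\ip ax\ge\beta$. We answer it in three steps. ``Old'' refers to the state before the query.

\medskip\noindent\textbf{Step 1: the new tolerance.}
A \emph{move} is a $\Theta_0$-neutral combination of at most one live block and at most $2\sigma$ switches of each type. Choose a move $z$ that maximizes $\mu=|\ip az|$, and set
\[
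a_{j+1}=a,\qquad\tau_{j+1}=\frac{\mu}{(D+1)\Theta}.
\]

\noindent\textbf{Claim.} \emph{If $y$ is the difference of two combinations of the same colour, then $|\ip ay|\le(2\sigma+1)\mu$.}

\begin{proof}[Proof of Claim]
Neutrality here refers to the first $j$ queries. Write $y=\sum_{h=1}^qc_hb_h$, where $q\le2\sigma$, $c_h\in\{-1,1\}$, and the $b_h$ are live blocks, not necessarily distinct. Let $s_{g,h}$ be the $h$th switch of type $g$, and put
\[
y_h=c_h\Big(b_h-\sum_g\psi_g(b_h)\,s_{g,h}\Big).
\]
Each $y_h$ is $(1+LC)$-neutral, so it is a move. The remainder $y-\sum_hy_h$ is a combination of at most $2\sigma$ switches of each type. It is $\Theta_0$-neutral because $y$ is $1$-neutral, so it is also a move. Thus $y$ is a sum of at most $2\sigma+1$ moves.
\end{proof}

By the claim, the values of $\ip a\cdot$ on one colour class lie in an interval of length $(2\sigma+1)(D+1)\Theta\,\tau_{j+1}$. By \eqref{eq:cube}, this interval is covered by $n^3$ intervals of length $\tau_{j+1}$. Refining the colouring accordingly gives the few colours property for $j+1$ queries. The property persists under later requests, because later live blocks are combinations of the present ones.

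If $z$ involves a live block, call that block $b_0$ and request it. From now on $z$ is a combination of frozen blocks.

\medskip\noindent\textbf{Step 2: the new absorber.}
In this step neutrality refers to all $j+1$ queries. Call a set of disjoint blocks \emph{independent} if no nontrivial combination of them is $1$-neutral.

Consider disjoint blocks each of which is live at some moment during this step. No $L+1$ of them are independent. Indeed, their $2^{L+1}>n^{3D}$ subset sums have support size at most $\sigma$, so two of these sums have the same colour.

An \emph{epoch} is the following procedure. Start with $A=\emptyset$. While there is a live block $b$ such that $A\cup\{b\}$ is independent, request $b$ and add it to $A$. An epoch makes at most $L$ requests. When it ends, every live block differs from some combination of $A$ by a $1$-neutral vector.

Run $N$ epochs, producing disjoint sets $A_1,\dots,A_N$ of frozen blocks. Let $G'$ be a maximal independent set of the blocks that are live at the end. Then $|G'|\le L$, and maximality gives the required vectors $\psi'(b)\in\{-1,0,1\}^{G'}$.

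It remains to construct the switches. Allot $KC^2$ epochs to each $g\in G'$, with no epoch allotted twice. At the end of any epoch, $g$ is a combination of at most $C$ blocks that are live at that moment, which we call its \emph{parts}. Over time the parts only merge, so at most $C$ different partitions of $g$ occur. Hence $g$ has the same parts, up to sign, at the end of at least $KC$ of its epochs. Divide $KC$ of these epochs into $K$ groups of $C$.

Within a group, assign a different epoch $t$ to each part, and replace that part by a combination of $A_t$ from which it differs by a $1$-neutral vector. This turns $g$ into a combination $s$ of frozen blocks such that $s-g$ is $C$-neutral. The support of $s$ has size at most $C^2L\le B$. Different groups use different epochs, so the resulting switches have disjoint supports.

\medskip\noindent\textbf{Step 3: the new assignment.}
The variables of the old live blocks are now partitioned into $b_0$ (if it exists) and the following \emph{pieces}: the new live blocks, the new switches, and the other newly frozen blocks that belong to no new switch. Each piece $\pi$ is a combination of at most $B$ old live blocks. Extending $\psi$ linearly, we therefore have $\|\psi(\pi)\|_\infty\le B$. Put $\psi'(\pi)=0$ for pieces that are not new units.

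The vectors $(\psi(\pi),\psi'(\pi))$ have dimension at most $2L$. By Fact~\ref{fact:balance} there are signs $v_\pi$ for the pieces such that
\begin{equation}\label{eq:signs}
\Big\|\sum_\pi v_\pi\psi(\pi)\Big\|_\infty\le E
\qquad\text{and}\qquad
\Big\|\sum_\pi v_\pi\psi'(\pi)\Big\|_\infty\le E .
\end{equation}
We define an assignment $x'$ by keeping $w$ and giving new signs $u'$ to the old units. The signs $v_\pi$ determine the signs of all old live blocks other than $b_0$. The units occurring in $z$, including $b_0$, get the signs that they have in $z$. We choose the signs of the remaining old switches so that
\begin{equation}\label{eq:same}
\sum_{\pi\text{ old}}u'_\pi\psi(\pi)=\sum_{\pi\text{ old}}u_\pi\psi(\pi).
\end{equation}
To see that this is possible, fix a type $g$. At least $K-2\sigma=2E+2\sigma+1$ switches of this type remain. By the old balance property and \eqref{eq:signs}, the sum that their signs must have is at most $E+E+2\sigma+1$ in absolute value. It has the right parity, because the left side of \eqref{eq:same} modulo $2$ does not depend on the signs.

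Let $\B'$ be the current position. Then $x'\in Q(\B')$. The vector $z$ is a combination of frozen blocks, and $x'$ agrees with $z$ on its support, so $x''=x'-2z$ also lies in $Q(\B')$. The two assignments agree on the new units, so by \eqref{eq:signs} both have the balance property for the new absorber.

The values $\ip a{x'}$ and $\ip a{x''}$ differ by $2\mu$, so one of them is at distance at least $\mu$ from $\beta$. Take the corresponding assignment as the new $x$, and answer the query as it does. By \eqref{eq:same}, \eqref{eq:absorb} and the neutrality of $z$, the assignment has changed by a vector that is $\Theta$-neutral for the first $j$ queries. This completes the answer to the query, at a cost of at most $1+LN$ requests.

\medskip\noindent\textbf{At the leaf.}
After at most $D$ queries we reach a leaf. While its clause meets a live block, request that block. This takes at most $k$ requests. Then repeat Step 3 with $z=0$, with no new switches, and with $\psi'=0$. This changes the assignment once more by a $\Theta$-neutral vector, and yields an assignment $x^*\in Q(\B')$. By Lemma~\ref{lem:freeze}(ii), $x^*$ satisfies the clause at the leaf.

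Finally we check that $x^*$ reaches this leaf. When query $i$ was answered, $\ip{a_i}x$ was at distance at least $(D+1)\Theta\tau_i$ from the threshold. The assignment has since changed at most $D$ times, so this value has moved by at most $D\Theta\tau_i$. If $\tau_i>0$ it has not crossed the threshold, and if $\tau_i=0$ it has not moved at all. So $x^*$ gives all the recorded answers and the tree errs on it. This contradiction proves Theorem~\ref{thm:main}.\qed

\section{Lower Bounds for Random CNFs}

Throughout this section $k\ge3$ and $0<\gamma\le k-2$ are constants, and $m\le n^{k-1-\gamma}$. Random formulas have the weak expansion that we need in this whole range.

\begin{lem}\label{lem:expand}
Let $\eps=\min\{1,\gamma/10\}$ and $r=\lfloor n^{4\gamma/(5(k-2))}\rfloor$. With high probability, $F\sim\F(m,n,k)$ is $(r,\eps)$-expanding.
\end{lem}
\begin{proof}
Fix $t\le r$ and let $v=\lfloor(1+\eps)t\rfloor$, so that $v\le2t\le n$ for large $n$. A random clause lies inside a given set of $v$ variables with probability at most $(v/n)^k$. Hence the probability that some $t$ clauses contain at most $v$ variables is at most
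\[
\binom mt\binom nv\Big(\frac vn\Big)^{kt}
\le\Big[\frac{e^3m}{t}\Big(\frac{2t}n\Big)^{k-1-\eps}\Big]^t
\le\big[e^32^k\,n^{\eps-\gamma}\,r^{k-2}\big]^t
\le\big[e^32^k\,n^{-\gamma/10}\big]^t .
\]
The sum of these bounds over $t\ge1$ is $o(1)$.
\end{proof}

\begin{thm}\label{thm:random}
Let $F\sim\F(m,n,k)$ and $\lambda=n^{\gamma/(7(k-2))}$. With high probability the following hold.
\begin{enumerate}
\item Every tree-like semantic Cutting Planes refutation of $F$ has length at least $2^\lambda$.
\item Every semantic Cutting Planes refutation of $F$ in space $s$ has length at least $2^{\lambda/s}$.
\item Every Stabbing Planes refutation of $F$ has depth at least $\lambda$.
\end{enumerate}
\end{thm}
\begin{proof}
If $F$ is satisfiable there is nothing to prove. Otherwise, whenever $F$ has the expansion of Lemma~\ref{lem:expand}, Theorem~\ref{thm:main} gives
\[
\LDT(F)=\Omega\big(n^{4\gamma/(25(k-2))}/\log^{4/5}n\big).
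\]
Since $4/25>1/7$, this exceeds $\lambda$ by a polynomial factor. Now apply Proposition~\ref{prop:sim}.
\end{proof}

A Resolution step is a semantic Cutting Planes step, so the DPLL upper bound of \cite{bkps} applies to tree-like semantic Cutting Planes. Combining it with Theorem~\ref{thm:random} gives the following.

\begin{cor}
Let $0<\gamma<k-2$ and $m=\lfloor n^{k-1-\gamma}\rfloor$. With high probability, the shortest tree-like semantic Cutting Planes refutation of $F\sim\F(m,n,k)$ has length $\ell$ with
\[
n^{\gamma/(7(k-2))}\ \le\ \log\ell\ \le\ O\big(n^{\gamma/(k-2)}\big).
\]
\end{cor}

For example, random 3-CNFs with $n^{1.9}$ clauses are refuted in polynomial time by a spectral algorithm \cite{fo}, but they need tree-like Cutting Planes refutations of length $2^{n^{1/70}}$.

\subsection{Semidefinite Cuts}

The Freezing Lemma also shows that the semidefinite cuts of Lov\'asz and Schrijver \cite{ls} do not reach the spectral threshold in few rounds. For a convex set $\mathcal K\subseteq[-1,1]^n$, the set $N_+(\mathcal K)$ consists of the points $p$ for which there is a positive semidefinite matrix $Y$, indexed by $\{0,\dots,n\}$, with the following properties. Its diagonal entries are $1$, it has $Y_{0i}=p_i$, and for each $i\ge1$ the vectors $Y(e_0\pm e_i)$ lie in the cone $\{(t,ty):t\ge0,\ y\in\mathcal K\}$. Let $\mathcal K_F$ be the set of points of $[-1,1]^n$ that satisfy the clause inequalities of $F$.

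\begin{prop}
If $F$ is $(r,\eps)$-expanding and $R=\lfloor\eps^2r/15\rfloor\ge1$, then $N_+^R(\mathcal K_F)\ne\emptyset$. In particular, for $F\sim\F(m,n,k)$, with high probability $\Omega(n^{4\gamma/(5(k-2))})$ rounds of $N_+$ do not refute $F$.
\end{prop}
\begin{proof}
Take a position $\B$ reached after at most $j$ requests. Fix the signs of some frozen blocks, and give all other blocks independent uniform signs. This defines a random $x\in Q(\B)$, and we call its mean a \emph{point of level $j$}. We show by downward induction on $j\le R$ that every point $p$ of level $j$ lies in $N_+^{R-j}(\mathcal K_F)$.

First, $p\in\mathcal K_F$. By Lemma~\ref{lem:freeze}(ii), each clause is either satisfied on all of $Q(\B)$ or has two literals of mean $0$, and in both cases its inequality holds at $p$. This settles $j=R$.

For $j<R$, let $Y$ be the second moment matrix of $(1,x)$. Then $Y(e_0\pm e_i)$ is either zero or a positive multiple of $(1,p')$, where $p'$ is the mean of $x$ conditioned on $x_i=\pm1$. The point $p'$ is obtained from $p$ by fixing the sign of the block containing $x_i$. Request this block if it is live. All unfixed coordinates have mean $0$ however the responder merges them, so $p'$ is a point of level $j+1$. The induction hypothesis now gives $p\in N_+^{R-j}(\mathcal K_F)$. The second statement follows from Lemma~\ref{lem:expand}.
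\end{proof}

\end{document}
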